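\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qp}{\Q_p}
\newcommand{\Qpbar}{\bar{\Q}_p}
\newcommand{\Kbar}{\bar{K}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\uu}{\mathfrak{u}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\Ft}{\tilde{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Alb}{\operatorname{Alb}}
\newcommand{\Fil}{\operatorname{Fil}}
\newcommand{\Li}{\operatorname{Li}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Hdr}{H^1_{\mathrm{dR}}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

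\begin{document}
\title{Common zeros of $p$-adic integrals on curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Vologodsky integrals of two linearly independent meromorphic one-forms on a curve over a $p$-adic field have only finitely many common zeros over the algebraic closure. There is no assumption on $p$ or on the reduction, and the result contains the Manin--Mumford theorem for curves. For curves with good reduction we prove the analogue for iterated integrals: the inverse image of a subvariety of codimension two under the unipotent Albanese map is finite. Thus Chabauty--Coleman and Chabauty--Kim loci defined in codimension two remain finite over $\Qpbar$, and coprime polynomials in $p$-adic multiple polylogarithms have finitely many common zeros.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

The $p$-adic integrals of Coleman~\cite{Col85,CdS88}, and their extension by Vologodsky~\cite{Vol03} to varieties with arbitrary reduction, enter Diophantine geometry through their zeros. The torsion points on a curve are the common zeros of the integrals of all holomorphic forms. The rational points are zeros of some of these integrals when the Mordell--Weil rank is small~\cite{Col85b}, and Kim's method~\cite{Kim05,Kim09} uses iterated integrals in the same way when it is not.

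Over a finite extension of $\Qp$ the integral of a non-zero holomorphic form has finitely many zeros. Over the algebraic closure this fails, for three reasons. There are infinitely many residue discs, the zeros in one disc may accumulate at its boundary, and, if the reduction is bad, the integral on an annulus contains a term linear in the valuation~\cite{Sto19,KRZ16,BZ}. One still expects two independent integrals to have finitely many common zeros, as they impose two conditions on one variable. For the common zeros of all the holomorphic integrals, finiteness is the Manin--Mumford conjecture, proved by Raynaud~\cite{Ray83}. But two general forms do not come from a quotient of the Jacobian, so their common zeros have no interpretation as torsion points, and the same is true of iterated integrals. We show that finiteness holds nevertheless.

Throughout, $K/\Qp$ is a finite extension with uniformizer $\pi$ and residue field of $q$ elements, and $\nu$ is the valuation on $\Kbar$ with $\nu(\pi)=1$. We fix a branch of the logarithm with $\log\pi\in K$. Let $X$ be a smooth proper geometrically connected curve over $K$.

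\begin{theorem}\label{abelian}
Let $\omega_1,\omega_2$ be linearly independent meromorphic one-forms on $X$ and let $F_1,F_2$ be their Vologodsky integrals, with any constants of integration in $\Kbar$. Then $F_1$ and $F_2$ have only finitely many common zeros in $X(\Kbar)$.
\end{theorem}

For holomorphic forms this reads as follows.

\begin{corollary}\label{jacobian}
Embed $X$ in its Jacobian $J$ and let $W\subset\Lie J\otimes\Kbar$ be any linear subspace of codimension at least two. Then $X(\Kbar)\cap\log_J^{-1}(W)$ is finite.
\end{corollary}

The case $W=0$ is Raynaud's theorem. If $X$ has genus $g$ and $W$ is spanned by the logarithms of a group of rank at most $g-2$, we find that the Chabauty--Coleman locus is finite over $\Kbar$. This locus contains the points of $X$ in the division hull of the group, so the Mordell--Lang theorem for such groups follows too.

We turn to iterated integrals. Suppose that $X$ has a smooth proper model. Let $S\subset X$ be a possibly empty divisor whose closure is \'etale over $\OO_K$, and let $b\in X(K)$ reduce outside this closure. Let $U$ be the quotient of the de Rham fundamental group of $(X-S,b)$ by a term of its lower central series and put $U^0=\Fil^0U$. Comparing the Frobenius invariant path from $b$ to $x$~\cite{Bes02,Vol03} with a path in $\Fil^0$ gives the unipotent Albanese map~\cite{Kim09}
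\begin{equation*}
j:(X-S)(\Kbar)\longrightarrow (U^0\backslash U)(\Kbar)\;,
\end{equation*}
whose coordinates are iterated Coleman integrals. Our second result is a non-abelian Manin--Mumford theorem.

\begin{theorem}\label{iterated}
Let $Z_0\subset U^0\backslash U$ be a closed subvariety over $\Kbar$ of codimension at least two. Then $j^{-1}(Z_0)$ is finite. Moreover, for any closed subvariety $Z\subset (X-S)\times U^0\backslash U$ over $\Kbar$ of codimension at least two, only finitely many $x$ outside the residue discs of $S$ satisfy $(x,j(x))\in Z$.
\end{theorem}

Taking for $Z_0$ the Zariski closure of the image of a Selmer variety we get the following.

\begin{corollary}\label{kim}
Suppose that $X$, $S$ and $b$ are defined over $\Q$ and that the Selmer variety associated with $U$ has dimension at most $\dim(U^0\backslash U)-2$. Then the functions defining the Chabauty--Kim locus have finitely many common zeros in $(X-S)(\Qpbar)$.
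\end{corollary}

For $\PP^1-\{0,1,\infty\}$ the hypothesis holds in all large depths~\cite{Kim05}. For the corresponding dimension estimates on proper curves see the recent work of Zehavi~\cite{Zeh26}.

The closest earlier work is the proof of the Manin--Mumford theorem which combines Coleman's bound for the ramification of torsion points~\cite{Col87} with Buium's treatment of the unramified ones~\cite{Bui96}. Dogra and Pandit~\cite{Dog25,DP25,DP26} have extended this method to the Mordell--Lang and Zilber--Pink problems for curves. They work at large primes of good reduction and with points of which a multiple lies in a finitely generated or an algebraic subgroup. Serban~\cite{Ser21} has related results for formal groups. To our knowledge Theorem~\ref{abelian} is new already for two general holomorphic forms on a curve of genus three with good reduction.

The proofs are given in Section~\ref{sec:main}, assuming two propositions. From a common zero we build a long tuple of Galois conjugates at which the integrals are related by rigid analytic identities. If the zero is close to an unramified point we take its Frobenius conjugates, a device used by Hrushovski~\cite{Hru01} for torsion points. If not, we show in Section~\ref{sec:boundary} that it has many conjugates close to itself. Infinitely many such tuples would move in an analytic family. This is ruled out in Section~\ref{sec:diff}, which does not depend on the other sections, by a non-abelian relative of Buium's differential algebraic Mordell--Lang theorem~\cite{Bui92}. Bad reduction is handled with the description of the Vologodsky integral by Besser and Zerbes~\cite{BZ}. Section~\ref{sec:polylog} treats polylogarithms.

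The proofs give no explicit bounds. We also leave open the analogue of Theorem~\ref{iterated} for the iterated integrals on semi-stable curves studied in~\cite{KL22}, because Lemma~\ref{hodge} below fails when the reduction is bad.

\section{Proof of the main theorems}
\label{sec:main}

We first put the two theorems in a common form. Let $X'\subset X$ be affine and open, let $U$ be a unipotent group with Lie algebra $\uu$ and let $\alpha\in\Omega^1(X')\otimes\uu$. A \emph{character} is a linear form $\chi$ on $\uu/[\uu,\uu]$, which we also view as a homomorphism $U\to\Ga$. We call $\alpha$ \emph{non-degenerate} if $\chi(\alpha)$ is exact only for $\chi=0$. On $Y=X'\times U$ we have the form
\begin{equation*}
\theta=u^{-1}du-u^{-1}\alpha u\;.
\end{equation*}
If $dF=\alpha F$ and we write $u=F(x)g$, then $\theta=g^{-1}dg$. In each theorem we will have a non-degenerate $\alpha$, a locally analytic solution $F:X'(\Kbar)\to U(\Kbar)$ and a closed $Z\subset Y$ of codimension at least two, and the set to be bounded will be
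\begin{equation*}
\Xi=\{P\in X'(\Kbar)\;:\;(P,F(P))\in Z\}\;.
\end{equation*}

In the \emph{abelian case}, that of Theorem~\ref{abelian}, we take $U=\Ga^2$, $\alpha=(\omega_1,\omega_2)$, $F=(F_1,F_2)$ and $Z=X'\times\{0\}$. We may assume that $\alpha$ is non-degenerate. Indeed, if a non-trivial combination of the $\omega_i$ is $df$, then the non-constant function $f$ takes one fixed value on $\Xi$.

In the \emph{iterated case}, that of Theorem~\ref{iterated}, we enlarge $S$ to a non-empty divisor with \'etale closure and let $X'$ be its complement. A section of $\Fil^0$ of the path torsor over $X'$ turns the Frobenius invariant path into a solution $F$ as above, and $j=U^0F$. The characters correspond to the classes in $\Hdr(X-S)\subset\Hdr(X')$, so $\alpha$ is non-degenerate. If $\chi$ vanishes on $U^0$ then $\chi(\alpha)\in H^0(X,\Omega^1(\log S))$, because in depth one $j$ is given by the integrals of these forms. We write $Z$ also for the inverse image of $Z$, or of $Z_0$, in $Y$, and assume that it is not empty.

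We are free to replace $K$ by a finite extension. So we assume that $Z$ is defined over $K$ and that $F$ is Galois equivariant, which makes $\Xi$ Galois stable. We also assume that $X$ has a regular semi-stable model with smooth geometrically connected components, the smooth model in the iterated case, and that the points of $X-X'$ are $K$-rational with distinct reductions.

A \emph{chart} is a pair $(V,t)$, where $V\subset X'$ is the set of points reducing to a non-empty affine open subset of the smooth part of one component, and $t$ is a rational function with $|t|=1$ on $V$ whose reduction is \'etale there. Choose one chart on each component. What remains is a finite number of residue classes, which we may assume to be defined over $K$. Let $R$ be one of them and fix a component through its reduction. Near this reduction the model is \'etale over $\OO_K[t]$ or over $\OO_K[t,t']/(tt'-\pi)$, with $t$ a unit at the generic point of the component. Then $t$ belongs to a chart $(V,t)$ and identifies $R$ with the disc $|t|<1$ or the annulus $|\pi|<|t|<1$. If $R$ contains a point of $X-X'$ we arrange that $t$ vanishes there. We call $R$, together with this chart, an \emph{end}. An annulus has two ends, and in each of them we only need to consider the points with $\nu(t)\le1/2$.

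It therefore suffices to bound the part of $\Xi$ which lies in a family $\RR$ of one of the following two kinds.
\begin{enumerate}
\item $\RR$ consists of all the residue discs of a chart $(V,t)$. On $R\in\RR$ we use the coordinate $t_R=t-\tau_R$, where $\tau_R$ is the Teichm\"uller lift of the reduction of $t$ on $R$. We put $\NN=V$.
\item $\RR$ consists of one end $R$, and $t_R=t$. We let $\NN\subset X'$ be the affinoid of points with $\nu(t)\le1/2$ which reduce to a small affine neighborhood of the reduction of $R$.
\end{enumerate}
For the second assertion of Theorem~\ref{iterated} we omit the ends meeting $S$. From now on $\RR$ is fixed. For $P\in R\in\RR$ we write
\begin{equation*}
\eps(P)=\nu(t_R(P))\;.
\end{equation*}
The inertia group of $K$ preserves $R$ and $\eps$, and $P$ has at least $1/\eps(P)$ conjugates under it.

By \'etaleness, the substitution $t\mapsto(1+z)t$, $t'\mapsto t'/(1+z)$ lifts to an analytic map $\NN\times\{|z|<1\}\to\NN$, which we denote by $(x,z)\mapsto x_z$. Solving the differential equation along these discs gives an analytic map $\Pi:\NN\times\{|z|<1\}\to U$ with
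\begin{equation}\label{eq:transport}
F(x_z)=\Pi(x,z)F(x)\;.
\end{equation}
The Taylor coefficients of $\Pi$ in $z$ are rational functions of $x$ without poles on $\NN$.

There is a Coleman solution $\Ft$ on the wide open space of the component which agrees with $F$ on $V$ and on the discs. On an annulus, which occurs only in the abelian case, we have
\begin{equation}\label{eq:bz}
F=\Ft+c\cdot\nu(t)\;,\qquad c\in K^2\;.
\end{equation}
In the iterated case $\Ft=F$, and in the abelian case these assertions are Theorem~1.1 and Corollary~1.2 of~\cite{BZ}. Equation~\eqref{eq:transport} holds for $\Ft$ as well.

Next we choose a non-constant $Q\in\OO(U)$ for which $G=Q(\Ft)$ involves no logarithm on the members of $\RR$. In the abelian case $Q$ is a non-zero linear form, chosen for an end $R$ so that $Q(\alpha)$ has residue zero on $R$. In the iterated case, on an end meeting $S$ we have $F=H(t)\exp(N\log t)$ with $H$ meromorphic on the disc and $N\in\uu$. Elsewhere we put $N=0$. Let $Z_1$ be the projection of $Z$ to $U$. Under our assumptions the closure of $Z_1\exp(\Ga N)$ is a proper subvariety of $U$. Its ideal is a non-zero representation of the unipotent group $U^0\times\Ga$, acting on the left and on the right, and we let $Q$ be a non-zero invariant element. In all cases $G$ is a convergent Laurent series in $t_R$, meromorphic if $R$ is a disc, and it is not constant by Lemma~\ref{dense}. For $P\in\Xi\cap R$ we have
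\begin{equation}\label{eq:G}
G(P)=a(P)\in K\;,
\end{equation}
where $a(P)=-Q(c)\eps(P)$ on an annulus and $a(P)=0$ otherwise.

Finally, let $\OO^\dagger$ be the ring of overconvergent functions on $V$ and let $\phi$ be the $K$-linear lift of Frobenius with $\phi^*t=t^q$. In the iterated case the Frobenius invariance of the path means that
\begin{equation}\label{eq:frob}
\Ft\circ\phi=A\cdot\Phi(\Ft)
\end{equation}
on a wide open neighborhood of $V$, for some $A\in U(\OO^\dagger)$ and some automorphism $\Phi$ of $U$. In the abelian case this holds for a larger system. The space $\Hdr(\OO^\dagger)$ is finite dimensional and separated, so by Runge's theorem it is spanned by rational forms without poles on $V$ (see~\cite{Col89}). Add to $\omega_1,\omega_2$ a minimal list of such forms needed to span it. The resulting system, with $U=\Ga^m$ and $Z=\{u_1=u_2=0\}$, is still non-degenerate. Lift the Frobenius automorphism of $\Hdr(\OO^\dagger)$ to an automorphism $\Phi$ of $K^m$. Then~\eqref{eq:frob} holds by the Frobenius equivariance of Coleman integration. We pass to this larger system only when we use~\eqref{eq:frob}.

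The following two propositions are proved in Sections~\ref{sec:boundary} and~\ref{sec:diff}.

\begin{proposition}\label{cluster}
For every $M$ there are rational numbers $\rho,\eps_0>0$ such that every $P\in\Xi\cap R$, $R\in\RR$, with $\eps(P)<\eps_0$ has $M$ distinct Galois conjugates of the form $P_z$ with $\nu(z)\ge\rho$.
\end{proposition}

\begin{proposition}\label{rigid}
There is an integer $M$, depending only on $\alpha$ and $Z$, with the following property. Let $T$ be a smooth affinoid and let $y_i=(x_i,u_i):T\times U\to Y$, $1\le i\le M$, be maps which are analytic in $T$ and algebraic in $U$. Suppose that $y_i^*\theta=\Phi^{m_i}(\vartheta)$ for a $\uu$-valued form $\vartheta$, an endomorphism $\Phi$ of $\uu$ and integers $m_i\ge0$. Then there is a finite set $\Sigma\subset X(\Kbar)$ such that, at every $\Kbar$-point where all the $y_i$ lie in $Z$ and the $x_i$ are distinct, one of the $x_i$ lies in $\Sigma$.
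\end{proposition}

\begin{proof}[Proof of Theorems~\ref{abelian} and~\ref{iterated}]
Write $D(\rho)$ for the disc $\nu(z)\ge\rho$. Take $M$ from Proposition~\ref{rigid} and then $\rho$ and $\eps_0\le1/2$ from Proposition~\ref{cluster}.

Consider first the points $P\in\Xi$ with $\eps(P)<\eps_0$. For $T=\NN\times D(\rho)^M$ define
\begin{equation*}
y_i(x,z_1,\ldots,z_M,u)=\bigl(x_{z_i},\Pi(x,z_i)u\bigr)\;.
\end{equation*}
Writing locally $u=F(x)g$, we see from~\eqref{eq:transport} that $y_i^*\theta=g^{-1}dg$ for all $i$. Take $x=P$, $u=F(P)$ and the $z_i$ given by Proposition~\ref{cluster}. Then the $x_i$ are distinct conjugates of $P$ and $y_i=(x_i,F(x_i))\in Z$. By Proposition~\ref{rigid} a conjugate of $P$ lies in a fixed finite set, so there are finitely many such $P$.

Next consider the points with $\eps(P)\ge\eps_0$ when $\RR$ consists of the residue discs of $V$. Here we use a system satisfying~\eqref{eq:frob} and the corresponding $M$. Let $\sigma$ be a Frobenius element of the Galois group of $K$. Both $\sigma P$ and $\phi(P)$ lie in the disc $\sigma R$ and have $\eps\ge\eps_0$. Hence $\sigma P=\phi(P)_z$ with $z\in D(\eps_0)$. For $T=V\times D(\eps_0)^{M-1}$ define $y_1=(x,u)$ and
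\begin{equation*}
y_{i+1}=\bigl(\phi(x_i)_{z_i},\;\Pi(\phi(x_i),z_i)\,A(x_i)\,\Phi(u_i)\bigr)\;.
\end{equation*}
By~\eqref{eq:transport} and~\eqref{eq:frob}, if $u=F(x)g$ then $u_i=F(x_i)\Phi^{i-1}(g)$, so that $y_i^*\theta=\Phi^{i-1}(y_1^*\theta)$. For $x=P$, $u=F(P)$ and suitable $z_i$ we get $x_i=\sigma^{i-1}P$ and $y_i\in Z$. These $x_i$ are distinct if the reduction of $P$ has degree at least $M$, and by Proposition~\ref{rigid} there are finitely many such $P$. The other points lie in finitely many closed discs, on which $G$ has finitely many zeros.

There remain the points with $\eps(P)\ge\eps_0$ in an end. If the end is a disc, they are zeros of the non-zero meromorphic function $G$ on a closed disc. If it is an annulus, they lie in the closed annulus $\eps_0\le\nu(t)\le1/2$. By the Newton polygon, the number of solutions of $G=a$ there is bounded independently of $a$. By~\eqref{eq:G} the degree of $P$ over $K$ is then bounded. Thus $\eps(P)$, and with it $a(P)$, takes finitely many values, and there are finitely many $P$.
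\end{proof}

\section{Zeros near the boundary of a residue class}
\label{sec:boundary}

We prove Proposition~\ref{cluster} by comparing an upper bound for the number of zeros of $G-a$ on a circle with a lower bound for the number of zeros near each of them.

For a Laurent series $f=\sum f_nt^n$ put $w_\eps(f)=\min_n(\nu(f_n)+n\eps)$, and call the indices attaining the minimum \emph{dominant} at $\eps$. The function $w_\eps$ is concave in $\eps$, and its slopes are dominant indices. The number of zeros with $\nu(t)=\eps$, counted with multiplicity, is the difference between the largest and the smallest dominant index. For a power series, the largest dominant index is the number of zeros with $\nu(t)\ge\eps$.

Let $\nu_0$ be the valuation of $K(X)$ given by the component on which $V$ lies, and let $E$ be the completion. For $f\in K(X)^\times$ we have
\begin{equation}\label{eq:limit}
\nu(f(P))\longrightarrow\nu_0(f)\quad\text{as }\eps(P)\to0\;,\text{ uniformly in }R\in\RR\;.
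\end{equation}
The uniformity holds because the two sides are equal on all but finitely many $R$. For the same reason, if $0\ne f\in\OO^\dagger$ then $w_\eps(f|_R)$ is bounded, uniformly in $R$, for small $\eps$.

\begin{lemma}\label{upper}
There is a constant $C$ such that, for all small $\eps$ and all $R\in\RR$, the function $G-a$ has at most $C/\eps$ zeros on the circle $\nu(t_R)=\eps$. Here $a\in K$ is arbitrary if $R$ is an end, and $a=0$ otherwise.
\end{lemma}

\begin{proof}
For an end we subtract a constant from $Q$ so that $G$ has no constant term. A dominant index of $G-a$ is then either $0$ or dominant for $G$. The dominant indices of $G$ are bounded below as $\eps\to0$, uniformly in $R$. So it suffices to bound them above by $C/\eps$.

Let $\QQ'\subset\OO(U)$ be a finite dimensional subspace which contains $Q$ and is stable under $\Phi$ and under left translations. The substitution $u\mapsto A\Phi(u)$ defines a $\phi$-semilinear operator on $\QQ'\otimes\operatorname{Frac}\OO^\dagger$ whose linearization is bijective. On the span of the iterates of $Q$ the linearization is injective, hence surjective, so $Q$ is a combination of its positive iterates. By~\eqref{eq:frob} this gives
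\begin{equation*}
f_0G=\sum_{i=1}^df_i\cdot G\circ\phi^i\;,\qquad f_i\in\OO^\dagger\;,\ f_0\ne0\;.
\end{equation*}
For small $\eps$ we have $w_\eps(G\circ\phi^i|_R)=w_{q^i\eps}(G|_R)$. For an end this is clear from $\phi^*t=t^q$. For a residue disc, $\phi$ maps $\{\nu(t_R)\ge\eps\}$ onto $\{\nu(t_{\sigma R})\ge q\eps\}$ when $\eps<1/q$, and the expansions of $G$ on $R$ and on $\sigma R$ are Galois conjugate. Writing $w_\eps$ for $w_\eps(G|_R)$, we get a constant $C_0$, independent of $R$, with
\begin{equation*}
w_\eps\ge\min_{1\le i\le d}w_{q^i\eps}-C_0\qquad\text{for all small }\eps\;.
\end{equation*}
Suppose that $n>0$ is dominant at $\eps$. Then $w$ has slope at least $n$ on $(0,\eps)$, and the inequality at $q^{-d}\eps$ gives $n(q-1)q^{-d}\eps\le C_0$.
\end{proof}

Let $\QQ\subset\OO(U)$ be the finite dimensional space spanned by $1$ and the right translates of $Q$. We view $\Pi$ as an element of $U(E[[z]])$. We say that $\QQ$ is \emph{unbounded} if, for every $Q'\in\QQ\otimes E$ which is not in $E$, the series $Q'(\Pi)\in E[[z]]$ has unbounded coefficients.

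\begin{lemma}\label{lower}
Suppose that $\QQ$ is unbounded. For every $M'$ there are rational $\rho,\eps_0>0$ such that, if $\eps(P)<\eps_0$ and $0\ne Q'\in\QQ\otimes\Kbar$ vanishes at $1\in U$, then $Q'(\Pi(P,z))$ has at least $M'$ zeros in $D(\rho)$.
\end{lemma}

\begin{proof}
Let $Q_1,\ldots,Q_d$ be a basis of the functions in $\QQ$ vanishing at $1$, and write $(Q_i(\Pi))_i=\sum c_nz^n$ with $c_n\in K(X)^d$. No non-zero linear form on $E^d$ is bounded on the $c_n$. As $E$ is complete and discretely valued, it follows that the $c_n$ generate all of $E^d$ as an $\OO_E$-module.

Choose an integer $e$ with $\nu_0(c_n)\ge-e$ for $n<M'$. For some $n_1\ge1$, the columns of $\pi^{-e-2}I$ are $\OO_E$-linear combinations of $c_0,\ldots,c_{n_1}$. Approximating the coefficients, we find a matrix $B$ over $\OO_E\cap K(X)$ with
\begin{equation*}
\pi^{e+2}(c_0,\ldots,c_{n_1})B\equiv I\pmod{\pi\OO_E}\;.
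\end{equation*}
Now evaluate at $P$ and use~\eqref{eq:limit}. If $\eps(P)$ is small, the left hand side is congruent to $I$ modulo the maximal ideal, the entries of $B(P)$ have valuation greater than $-1/2$, and $\nu(c_n(P))>-e-1/2$ for $n<M'$.

Scale $Q'=\sum\lambda_iQ_i$ so that $\min\nu(\lambda_i)=0$. The coefficients $\lambda\cdot c_n(P)$ of $Q'(\Pi(P,z))$ then have valuation greater than $-e-1/2$ for $n<M'$, and less than $-e-3/2$ for some $n\le n_1$. So all the dominant indices at $\rho=1/n_1$ are at least $M'$.
\end{proof}

\begin{lemma}\label{hodge}
In the iterated case $\QQ$ is unbounded.
\end{lemma}

\begin{proof}
We first show that if $f\in E$ and $df\in\Omega^1(X')$, then $f\in\OO(X')$. Put $S'=X-X'$. At each closed point of the special fiber, after an unramified extension, $f$ has a two-sided Laurent expansion in a local parameter, which we take to vanish at the point of $S'$ if there is one. Comparing with $df$, we see that these expansions have poles bounded by $mS'$ for some $m$. Take $m$ so large that sections of $\OO(mS')$ on the special fiber lift to the model. Scale $f$ to be integral. Its reduction is such a section, so we can subtract a lift, divide by $\pi$ and repeat. In the limit we get $f\in H^0(X,\OO(mS'))$, as claimed. Thus the derivation $\partial=t\,d/dt$ of $E$ has kernel $K$, and $\chi(\alpha)$ has no primitive in $E$ for $\chi\ne0$.

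As in Robba's work~\cite{Rob75}, the bounded solutions define a subconnection. Indeed, from~\eqref{eq:transport} we get
\begin{equation*}
\bigl(\partial-(1+z)\tfrac{d}{dz}\bigr)\Pi=-\Pi\cdot\alpha(\partial)\;,
\end{equation*}
and the operator on the left preserves bounded series. Therefore the space of $Q'\in\QQ\otimes E$ with $Q'(\Pi)$ bounded is stable under $\partial-\alpha(\partial)$, where $\uu$ acts by right translation. By Lemma~\ref{subconn} it is spanned by a subrepresentation of $\QQ$. Suppose that this is larger than $K$. Then it contains a non-constant function which is invariant modulo constants, and so it contains a character $\chi\ne0$. The functions in $\QQ$ are left invariant under $U^0$, so $\omega=\chi(\alpha)$ is a non-zero element of $H^0(X,\Omega^1(\log S))$. Since $\chi(\Pi(x,z))=\int_x^{x_z}\omega$, the integral of $\omega$ is bounded on every residue disc of $V$.

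Let $\mathcal{J}$ be the generalized Jacobian of the model with modulus $S$. It is a semi-abelian scheme, say of dimension $h$, and $\omega$ comes from an invariant form on it. The summation map $V^h\to\mathcal{J}$ is \'etale at a general point of the special fiber, so it maps some product of residue discs onto a residue class of $\mathcal{J}$. The integral of $\omega$ is therefore a bounded homomorphism on the $\Kbar$-points of the formal group of $\mathcal{J}$. This group is $p$-divisible, so the homomorphism is zero and $\omega=0$, a contradiction.
\end{proof}

\begin{lemma}\label{bounded}
In the abelian case, if $\QQ$ is not unbounded then Lemma~\ref{upper} holds with $C$ in place of $C/\eps$.
\end{lemma}

\begin{proof}
Here $\QQ=K+KQ$, so the assumption is that the $c_n$ in $G(x_z)=G(x)+\sum_{n\ge1}c_n(x)z^n$ are bounded in $E$. As before, it suffices to bound the dominant indices of $G$ from above. Note that if the coefficients of positive index of a series have their least valuation at the index $n_0$, then no index larger than $n_0$ is dominant at any $\eps>0$.

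For the residue discs of $V$, take for $x$ the point of $R$ with $t_R=0$. Then $t_R=\tau_Rz$, and $\nu(c_n(x))\ge\nu_0(c_n)$. These valuations are integers or infinite, so such an $n_0$ exists for each $R$. An index minimizing $\nu_0(c_n)$ serves for all but finitely many $R$. For an end, write $G=\sum g_mt^m$. Then $c_n=\sum_m\binom mng_mt^m$, so $\nu(g_n)+n\eps\ge w_\eps(c_n)$. Letting $\eps\to0$ gives $\nu(g_n)\ge\nu_0(c_n)$ for $n\ge1$, and again $n_0$ exists.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{cluster}]
Put $\eps=\eps(P)$ and $a=a(P)$. The conjugates of $P$ under inertia, at least $1/\eps$ in number, are zeros of $G-a$ on the circle $\nu(t_R)=\eps$. If $\QQ$ is not unbounded, then Lemmas~\ref{hodge} and~\ref{bounded} bound $\eps$ from below and there is nothing to prove.

Otherwise apply Lemma~\ref{lower} with $M'\ge CM$, and shrink $\eps_0$ so that $\eps_0<\rho$ and Lemma~\ref{upper} applies. The discs $\{x_z:z\in D(\rho)\}$ partition the circle and are permuted by inertia. Hence all those which meet the orbit of $P$ contain the same number $m$ of its points, and there are at least $1/(m\eps)$ of them. For $P'$ in the orbit we have
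\begin{equation*}
G(P'_z)-a=Q'(\Pi(P',z))\;,\qquad Q'(u)=Q(u\Ft(P'))-a\;,
\end{equation*}
so by Lemma~\ref{lower} each of these discs contains at least $M'$ zeros of $G-a$. Lemma~\ref{upper} now gives $M'/(m\eps)\le C/\eps$, whence $m\ge M$.
\end{proof}

\section{A finiteness theorem in differential algebra}
\label{sec:diff}

In this section $X'$, $U$, a non-degenerate $\alpha$ and a closed $Z\subset Y$ of codimension at least two are given over an algebraically closed field $k$ of characteristic zero. For a field $L\supset k$ and $y\in Y(L)$ we write $\theta_y\in\Omega_{L/k}\otimes\uu$ for the pullback of $\theta$. It can be evaluated on a derivation of $L$.

\begin{theorem}\label{differential}
For every $r$ there is an $M$ with the following property. Let $(L,\delta)$ be a differential field whose constants contain $k$, and let $y_1,\ldots,y_M\in Z(L)$ have distinct non-constant images in $X'(L)$. Then the vectors $\theta_{y_i}(\delta)\in\uu\otimes L$ span a space of dimension greater than $r$ over the constants.
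\end{theorem}

\begin{proof}[Proof of Proposition~\ref{rigid}]
Take $M$ from the theorem with $k=\Kbar$ and $r=\dim U$. The conditions $y_i\in Z$ define a closed subscheme of the noetherian scheme $\operatorname{Spec}(\OO(T)\otimes\OO(U))$. Consider one of its reduced irreducible components which has a $\Kbar$-point $\xi$ where the $x_i$ are distinct. It suffices to show that some $x_i$ takes finitely many values on this component.

Suppose not, and choose non-zero $f_i\in\OO(X')$ vanishing at $x_i(\xi)$. The product of the $f_i\circ x_i$ is a non-zero element of the maximal ideal at $\xi$. The completed local ring has a one dimensional quotient domain in which this element remains non-zero. Normalizing, we get a formal arc through $\xi$, and so points $y_i\in Z(\Kbar[[s]])$ whose images in $X'$ are distinct and non-constant. The vectors $\theta_{y_i}(d/ds)$ are the images of a single vector under powers of $\Phi$. By Cayley--Hamilton they span a space of dimension at most $\dim U$ over $\Kbar$, contradicting the theorem.
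\end{proof}

For the theorem we need two lemmas.

\begin{lemma}\label{subconn}
Let $d:L\to\Omega$ be a derivation from a field of characteristic zero to an $L$-vector space, with kernel $k'$. Let $U$ be a unipotent group over $k'$, and let $\vartheta\in\Omega\otimes\uu$ satisfy $\chi(\vartheta)\notin dL$ for all characters $\chi\ne0$. Let $W$ be a finite dimensional representation of $U$ and put $\nabla=d+\vartheta$ on $W\otimes L$. Then $\ker\nabla=W^U$, and every $\nabla$-stable subspace of $W\otimes L$ is spanned by a subrepresentation of $W$.
\end{lemma}

\begin{proof}
We use induction on $\dim W$. Let $\nabla w=0$ and choose $0\ne e\in W^U$. Applying the lemma to $W/k'e$, we can write $w=w_0+fe$ with $f\in L$, $w_0\in W$ and $\xi w_0=\chi(\xi)e$ for all $\xi\in\uu$. Then $\chi$ is a character and $df+\chi(\vartheta)=0$. Hence $\chi=0$ and $f\in k'$, so $w\in W^U$.

Now take a non-zero $\nabla$-stable subspace and a complete $U$-stable flag $(W_i)$. The first $W_i\otimes L$ which meets the subspace does so in a line. A generator of this line with constant image in $(W_i/W_{i-1})\otimes L$ is killed by $\nabla$, so it lies in $W^U$. We divide by it and use induction.
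\end{proof}

\begin{lemma}\label{dense}
Let $k\subset k'\subset L$ with $k'$ algebraically closed, and let $y=(x,u)\in Y(L)$ with $x\notin X'(k')$. Then the image of $\theta_y$ in $\Omega_{L/k'}\otimes\uu$ satisfies the hypothesis of Lemma~\ref{subconn}. Furthermore, if $F$ is a local solution of $dF=\alpha F$ and $0\ne Q\in\OO(U)$, then $Q(F)\ne0$.
\end{lemma}

\begin{proof}
We have $\chi(\theta_y)=d\chi(u)-x^*\chi(\alpha)$. If $x^*\chi(\alpha)=df$ in $\Omega_{L/k'}$, then $f$ is algebraic over $k'(X')$, and taking the trace shows that $\chi(\alpha)$ is exact over $k'$. So $\chi=0$. For the second assertion, the elements of $\OO(U)\otimes k(X')$ which vanish on $F$ form a subconnection. By Lemma~\ref{subconn} it is spanned by a subspace of $\OO(U)$ stable under left translation. This subspace vanishes at a point of $U$, so it is zero.
\end{proof}

We will use the Lie derivative $\LL_D$ along a derivation $D$ of $L$. From $d\theta+\frac12[\theta,\theta]=0$ and Cartan's formula we get
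\begin{equation}\label{eq:cartan}
\LL_D\theta_y=(d+\ad\theta_y)\bigl(\theta_y(D)\bigr)\;.
\end{equation}
The first step below adapts the argument of Ax~\cite{Ax71}. For Ax--Schanuel theorems for iterated integrals see~\cite{Has21}.

\begin{proof}[Proof of Theorem~\ref{differential}]
We may assume that $k$ is countable. Suppose that the assertion fails for all $M$. An ultraproduct of counterexamples is a differential field $L$, with constants $C$, together with $v_1,\ldots,v_r\in\uu\otimes L$, such that the points $y\in Z(L)$ with
\begin{equation}\label{eq:span}
\theta_y(\delta)=\sum a_iv_i\;,\qquad a_i\in C\;,
\end{equation}
have uncountably many non-constant images in $X'(L)$. Enlarging $L$, we may assume that it is algebraically closed and that $\delta$ is surjective. Choose a countable differential subfield $L_0$ with the same two properties which contains $k$ and the coordinates of the $v_i$. Then there is a point $y$ satisfying~\eqref{eq:span} whose image $x$ lies neither in $X'(L_0)$ nor in $X'(C)$. We will derive a contradiction from this.

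Replace $k$ by $L_0\cap C$ and $Z$ by the Zariski closure of $y$ over $k$. The fields $L_0$ and $C$ are algebraically closed and linearly disjoint over $k$. Let $L_1$ be the algebraic closure of their compositum in $L$. Since $\delta$ is surjective on $L_0\otimes_kC$ and $U$ is unipotent, there is a $g\in U(L_1)$ with $g^{-1}\delta g=\sum a_iv_i$. Put $y'=yg^{-1}=(x,u)$ and $\Theta=\theta_{y'}$. Then $\Theta(\delta)=0$, so $\LL_\delta\Theta=0$ by~\eqref{eq:cartan}.

\emph{Step 1: we may assume that $y\in Y(L_1)$.}
The operator $\LL_\delta$ acts on $\Omega_{L/L_0}$ and on $\Omega_{L/L_1}$. In either space, elements of its kernel which are linearly independent over $C$ remain so over $L$, as one sees by applying $\LL_\delta$ to a shortest relation. Let $\hh\subset\uu\otimes L$ be the space of values $\Theta(D)$, for $D$ a derivation of $L/L_1$. Its annihilator is the space of linear relations among the components of $\Theta$ in $\Omega_{L/L_1}$, so it is defined over $C$. If $\ell$ is such a relation with coefficients in $C$, then the image of $\ell(\Theta)$ in $\Omega_{L/L_0}$ lies in $L\,dC$ and is killed by $\LL_\delta$. Hence
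\begin{equation}\label{eq:const}
\ell(\Theta)\in C\,dC\subset\Omega_{L/L_0}\;.
\end{equation}
Consequently $\ell(\LL_D\Theta)=0$ in $\Omega_{L/L_0}$ for every $D$ as above. By~\eqref{eq:cartan} this says that $\hh$ is stable under the connection $d+\ad\Theta$ relative to $L_0$. As $x\notin X'(L_0)$, the two lemmas show that $\hh$ is an ideal defined over $L_0$. Being also defined over $C$, it comes from a normal subgroup $H\subset U$ defined over $k$.

We have $\dim\hh\le\operatorname{trdeg}(L_1(y)/L_1)\le\dim Z<\dim U$. So there is a character $\chi\ne0$ vanishing on $\hh$. Then $\chi(\Theta)=0$ in $\Omega_{L/L_1}$, and Lemma~\ref{dense} gives $x\in X'(L_1)$. Therefore $\Theta=u^{-1}du$ in $\Omega_{L/L_1}$. It follows that $u$ has transcendence degree $\dim H$ over $L_1$ and that its image in $U/H$ is $L_1$-rational. The Zariski closure of $y$ over $L_1$ is thus the coset $yH$, and since $y$ is generic in $Z$ we get $ZH=Z$. We replace $U$ by $U/H$ and $Z$ by $Z/H$, which preserves the codimension and the non-degeneracy. Now $y,y'\in Y(L_1)$ and~\eqref{eq:const} holds for every $\ell$.

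\emph{Step 2: $U$ is commutative.}
We have $\Omega_{L_1/k}=(L_1\otimes\Omega_{L_0/k})\oplus(L_1\otimes\Omega_{C/k})$. Write $\Theta=\gamma+\beta$ accordingly. By~\eqref{eq:const} we have $\beta\in\Omega_{C/k}\otimes\uu$. Let $D$ be a derivation of $L_0/k$, extended to $L_1$ so as to kill $C$. In $\Omega_{L_1/L_0}$ we have $\LL_D\Theta=\LL_D\beta=0$. By~\eqref{eq:cartan} and the lemmas, $\Theta(D)=\gamma(D)$ lies in $\mathfrak{z}\otimes L_0$, where $\mathfrak{z}$ is the center of $\uu$. Thus $\gamma\in\Omega_{L_0/k}\otimes\mathfrak{z}$. A character $\chi$ of $\uu/\mathfrak{z}$ therefore has $\chi(\Theta)=0$ in $\Omega_{L_1/C}$. As $x\notin X'(C)$, Lemma~\ref{dense} gives $\chi=0$. Hence $\uu=\mathfrak{z}$. In particular $d\Theta=0$, so both $\gamma$ and $\beta$ are closed.

\emph{Step 3: $Z$ is a curve over an elliptic curve.}
Choose smooth affine $k$-varieties $W_0$ and $W_1$ with function fields in $L_0$ and in $C$, on which $\gamma$ and $\beta$ are regular, and an \'etale $W\to W_0\times W_1$ with function field in $L_1$ on which $y'$ is regular. For every $\chi$ we have $x^*\chi(\alpha)=d\chi(u)-\chi(\gamma)-\chi(\beta)$, so the class of $x^*\chi(\alpha)$ in $\Hdr(W)$ comes from $W_0\times W_1$.

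We use the semi-abelian Albanese variety~\cite{Ser59}, which has the same $\Hdr$ as the variety itself. Let $A_0$ be the connected kernel of the surjection $\Alb W\to\Alb W_0\times\Alb W_1$, and let $B$ be the quotient of $\Alb X'$ by the image of $A_0$. The classes of the $\chi(\alpha)$ vanish on $A_0$, so they come from $B$. Since $Z$ dominates $X'$ and has codimension at least two, we get
\begin{equation}\label{eq:dims}
\dim\Hdr(B)\ge\dim U\ge2\;.
\end{equation}
The group $\Alb W/A_0$ is isogenous to $\Alb W_0\times\Alb W_1$. Hence a non-zero multiple $\iota:X'\to B$ of the natural map satisfies
\begin{equation*}
\iota\circ x=b_0+b_1
\end{equation*}
for morphisms $b_i:W_i\to B$. The curve $\iota(X')$ generates $B$. Neither $b_i$ is constant, because $x$ is not defined over $L_0$ or over $C$. The closure of $\iota(X')$ contains $b_0(W_0)+b_1(W_1)$, so it has an infinite stabilizer, and $\dim B=1$. By~\eqref{eq:dims}, $B$ is an elliptic curve and $\dim U=2$. So $Z$ is a curve.

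\emph{Step 4: the contradiction.}
Let $\eta$ be the pullback of a non-zero invariant form of $B$ to the smooth proper model of $Z$. It is holomorphic, and its value $w=\eta_y(\delta)$ depends only on $b_0$, so $w\in L_0^\times$. Let $D$ be the derivation of $k(Z)$ dual to $\eta$, so that $(Df)(y)=w^{-1}\delta(f(y))$. For a character $\chi$ put $f=\chi(\theta)|_Z/\eta\in k(Z)$. By~\eqref{eq:span}, $f(y)$ lies in $\sum L_0a_i$, and therefore so do all the $(D^nf)(y)$. As $y$ is a generic point of $Z$ over $L_0$, the functions $D^nf$ span a finite dimensional space over $k$. But $D$ increases the order of every pole, so $f$ is constant. Thus all the forms $\chi(\theta)|_Z$ lie in $k\eta$. Since $\dim U=2$, some $\chi\ne0$ has $\chi(\theta_y)=0$, contradicting Lemma~\ref{dense}.
\end{proof}

\section{The case of polylogarithms}
\label{sec:polylog}

Let $X=\PP^1$ and $S=\{0,1,\infty\}$, with $p$ arbitrary. The $p$-adic multiple polylogarithms~\cite{Fur04} are the iterated Coleman integrals of $dz/z$ and $dz/(1-z)$, indexed by the words in two letters. The $\Qpbar$-algebra they generate is a polynomial algebra on the functions indexed by Lyndon words. Among these generators are $\log z$ and the classical polylogarithms $\Li_n(z)$, $n\ge1$.

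\begin{corollary}\label{polylog}
Two coprime elements of this algebra have only finitely many common zeros in $\Qpbar-\{0,1\}$.
\end{corollary}

\begin{proof}
Here $U^0$ is trivial. Up to right multiplication by a constant, which accounts for the base point, $j$ is the generating series of the multiple polylogarithms. In sufficiently large depth the two elements are therefore the pullbacks of coprime elements of the polynomial ring $\OO(U)$. Their common zero locus in $U$ has codimension at least two, and Theorem~\ref{iterated} applies.
\end{proof}

For example, $\Li_m$ and $\Li_n$ have finitely many common zeros when $m\ne n$, and an element which is not divisible by $\log z$ vanishes at only finitely many roots of unity. The corollary has the same form as Shapiro's conjecture on the common zeros of two complex exponential polynomials, which was deduced from Schanuel's conjecture in~\cite{DMT14}.

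The function $\log z$ shows that codimension one is not enough in any of our results, and its zeros illustrate the two constructions of Section~\ref{sec:main}. A root of unity $\zeta$ of large order prime to $p$ has the distinct Frobenius conjugates $\zeta,\zeta^q,\zeta^{q^2},\ldots$. A root of unity $\zeta$ of large $p$-power order has the conjugates $\zeta\zeta'$, with $\zeta'$ of bounded $p$-power order, as in Proposition~\ref{cluster}. These tuples do move in analytic families, namely $(z,z^q,z^{q^2},\ldots)$ and $(z\zeta')_{\zeta'}$. Theorem~\ref{differential} says that a second equation bounds the length of such families.

\end{document}
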